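\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb N}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfn}{\mathsf n}
\newcommand{\sfe}{\mathsf e}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmAlfa}{Theorem}
\renewcommand{\thethmAlfa}{\Alph{thmAlfa}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
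\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The uniform structure of $L_p$]{Value functions, non-linear absorption and the uniform structure of $L_p$ for $1<p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $1<p<2$, the space $L_p$ is uniformly homeomorphic to a complemented subspace of itself which contains no isomorphic copy of $L_p$. In this range of exponents, this gives a negative answer to the question whether $L_p$ is determined by its uniform structure. The homeomorphism and its inverse are Lipschitz at large distances and H\"older at small distances, with any prescribed exponent less than $1$. We deduce that uncountably many mutually non-isomorphic Banach spaces are uniformly homeomorphic to $L_p$.
\end{abstract}

\maketitle

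\section{Introduction}

A Banach space is \emph{determined by its uniform structure} if every Banach space uniformly homeomorphic to it is linearly isomorphic to it. P.~Enflo \cite{Enflo} proved that Hilbert space has this property. M.~Ribe \cite{Ribe84} found the first separable space without it, and uniformly convex examples followed (see \cite{AL,JLS,Kalton}). J.~Bourgain \cite{Bourgain} and E.~Gorelik \cite{Gorelik} distinguished $\ell_p$ from $L_p=L_p[0,1]$, for $1<p<2$ and $2<p<\infty$ respectively. Johnson, Lindenstrauss and Schechtman \cite{JLS} then showed that $\ell_p$ is determined by its uniform structure for $1<p<\infty$. Their work left open the same question for $L_p$. We refer to \cite[Chapter 10]{BL} and \cite{BaL} for the history of this classification problem.

Several results point towards a positive answer. For $1<p<\infty$, a space Lipschitz equivalent to $L_p$ is isomorphic to $L_p$ \cite{HM}, and a space uniformly homeomorphic to $L_p$ is isomorphic to a complemented subspace of $L_p$ \cite{Ribe78,HM}. For $p\ne2$, Kalton and Randrianarivony \cite{KR} proved that this subspace cannot be $\ell_p\oplus\ell_2$. Our main result is that the answer is nevertheless negative for every $p\in(1,2)$.

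\begin{thmAlfa}\label{A}
Let $1<p<2$ and $0<\alpha<1$. There exist a Banach space $Y$, a bijection $H:L_p\to Y$ and a constant $C$ with the following properties.
\begin{enumerate}[(i)]
\item $Y$ is isomorphic to a complemented subspace of $L_p$, and no subspace of $Y$ is isomorphic to $L_p$.
\item The moduli of continuity of $H$ and $H^{-1}$ are at most $C\max\{t,t^\alpha\}$.
\end{enumerate}
In particular, $L_p$ is determined neither by its uniform structure nor by its coarse Lipschitz structure.
\end{thmAlfa}

By the Lipschitz rigidity just recalled, $\alpha=1$ is impossible.

\smallskip
The norms of Section 6 are loosely inspired by the renorming argument of Causey, Fovelle and Lancien \cite{CFL}. They consider the value functions of games of finite horizon on trees, which are suprema with a penalty term. They average over the horizon, so that the cost of one more move telescopes. This gives norms, each of which behaves well only above a prescribed threshold, and the existence of such norms is a coarse Lipschitz invariant. We use similar devices to build an equivalence rather than an invariant. A value function on a tree fixes the scales of our construction, penalized suprema provide the norms which make it invertible, and telescoping time averages define $Y$.

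\smallskip
In Section 2 we introduce two spaces $X$ and $Z$, both isomorphic to $L_p$, and a semigroup $(\widetilde P_t)$ on $Z$ which resamples independent random variables. The space $Y\subset Z$ is a Besov space for this semigroup. In Section 3 we show that it does not contain $L_p$. The argument combines an analogue of Rosenthal's theorem on convolution by a biased coin \cite{Rosenthal} with the limiting square functions of \cite[Section 9]{JMST}.

\smallskip
Sections 4 to 7 contain the proof of the following absorption theorem.

\begin{thmAlfa}\label{B}
There exist a Lipschitz equivalence $H:X\oplus Z\to Z$ and a constant $K$ such that every vector of the form $z'=H(x,z)-z$ satisfies
\[
\forall t>0,\qquad \|\widetilde P_tz'-z'\|_Z\le Kt^{1/p}.
\]
\end{thmAlfa}

Let us describe the mechanism. Vectors of $X\oplus Z$ have coordinates indexed by the dyadic intervals $I$. In each coordinate, $H$ makes room for $x_I$ by a shift along copies of a function $v_I^a$. This function is almost invariant under the semigroup, but it depends on the family $a=(a_I)$ of the sizes of all the coordinates. It is constructed in Sections 4 and 5. In Section 6 we construct norms with which to measure these sizes. In Section 7 we arrange that the shift preserves $a$ exactly, so that it can be undone.

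Some ideas come from other sources. Using a different summand at each distance from the origin goes back to \cite{Ribe84}. The scheme of absorbing a space by a bijection whose difference with a projection takes values in a smaller space is inspired by the recent Lipschitz examples of \cite{O1,O2}. The selection rule of Section 5 is a smooth variant of correlated sampling \cite{KT,Holenstein}.

\smallskip
In Section 8 we prove Theorem \ref{A}, and we combine it with the spaces of Bourgain, Rosenthal and Schechtman \cite{BRS} to obtain our last result.

\begin{thmAlfa}\label{C}
For $1<p<2$, there are uncountably many mutually non-isomorphic Banach spaces which are uniformly homeomorphic to $L_p$.
\end{thmAlfa}

\section{The spaces}

All Banach spaces are real. We fix $p\in(1,2)$ and denote by $q$ its conjugate exponent. The letters $c,C$ denote positive constants which may change from line to line.

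Let $\D=\bigcup_{n\ge0}\D_n$ be the set of dyadic subintervals of $[0,1)$, where those in $\D_n$ have length $2^{-n}$. Inclusions are not assumed to be strict. We denote by $I^+,I^-$ the halves of $I$, and we set $h_I=\one_{I^+}-\one_{I^-}$. We write $\langle f\rangle_I$ for the mean of $f$ on $I$ and $\mathcal Mf$ for the dyadic maximal function. For a real family $x=(x_I)_{I\in\D}$, let
\[
S(x)=\Big(\sum_Ix_I^2\one_I\Big)^{1/2},\qquad \|x\|_X=\|S(x)\|_p.
\]
Since the Haar system is unconditional, the space $X$ of families of finite norm is isomorphic to $L_p$. Its unit vectors are denoted by $e_I$.

We shall use five classical inequalities. Let $(\G_n)$ be a filtration, let $(n_i)$ be arbitrary indices and let $1<r<\infty$. Stein's inequality \cite{Stein} and the dual form of Doob's inequality are
\begin{align}
\Big\|\Big(\sum_i\E[f_i|\G_{n_i}]^2\Big)^{1/2}\Big\|_r&\le C_r\Big\|\Big(\sum_if_i^2\Big)^{1/2}\Big\|_r,\label{stein}\\
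\Big\|\sum_i\E[f_i|\G_{n_i}]\Big\|_r&\le r\Big\|\sum_if_i\Big\|_r\qquad(f_i\ge0).\label{doob}
\end{align}
For a non-negative adapted sequence $(f_n)$, we have the Burkholder--Rosenthal inequality \cite{Burkholder}
\begin{equation}\label{BR}
\Big\|\sum_nf_n\Big\|_r\le C_r\Big\|\sum_n\E[f_n|\G_{n-1}]\Big\|_r+C_r\Big(\sum_n\|f_n\|_r^r\Big)^{1/r}.
\end{equation}
(In this form it follows from H\"older's inequality, since the partial sums satisfy $F_n^r-F_{n-1}^r\le C_r(f_nF_{n-1}^{r-1}+f_n^r)$.) Finally, the Fefferman--Stein \cite{FS} and Burkholder--Gundy \cite{BG} inequalities give
\begin{align}
\Big\|\Big(\sum_i(\mathcal Mf_i)^2\Big)^{1/2}\Big\|_p&\le C_p\Big\|\Big(\sum_if_i^2\Big)^{1/2}\Big\|_p,\label{FS}\\
\Big\|\sum_Ix_Ih_I\Big\|_{p/2}&\le C_p\|S(x)\|_{p/2}.\label{BG}
\end{align}

Give each point of $\{2^{-n}:n\ge1\}$ a mass equal to its value. A variable $U$ with this law satisfies
\begin{equation}\label{geom}
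\tau\le\PP(U\le\tau)\le2\tau\qquad(0\le\tau\le1/2).
\end{equation}
Let $(\Omega,\PP)$ be the product of copies of this space indexed by $\zz\times\D$, with coordinates $U_{k,J}$. We write $\omega_k=(U_{k,J})_{J\in\D}$ and $\F_k=\sigma(\omega_j:j\le k)$. Let $\omega'$ be obtained from $\omega$ by resampling each coordinate independently with probability $1-e^{-t}$, and set $P_tf(\omega)=\E[f(\omega')|\omega]$.

With the counting measure on $\zz$, let
\[
E=L_p(\zz\times\Omega),\qquad Z=L_p\big(\zz\times\Omega;\ell_2(\D\times\nn)\big).
\]
Both $Z$ and $\ell_p(Z)$ are isomorphic to $L_p$. We view $z\in Z$ as a family $(z_{I,i})$ in $E$. For a family $(z_I)_{I\in\D}$ in $E$ we also write $\|(z_I)\|_Z=\|(\sum_Iz_I^2)^{1/2}\|_E$. The formula
\[
(\widetilde P_tz)(n,\cdot)=P_{2^{-np}t}\,z(n,\cdot)\qquad(n\in\zz)
\]
defines a strongly continuous semigroup of contractions on $Z$.

\begin{definition}
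A vector $z\in Z$ is \emph{$K$-regular} if $\|\widetilde P_tz-z\|_Z\le Kt^{1/p}$ for all $t>0$.
\end{definition}

Fix $\alpha\in(0,1)$ and choose $\varrho$ with $\varrho^{(1-\alpha)/p}\ge4$. Set $M_{-1}=0$ and
\[
M_j=\varrho^{j}\int_{\varrho^{-j}}^{2\varrho^{-j}}\widetilde P_t\,dt\quad(j\ge0),\qquad
\Gamma z=\big(2^j(M_j-M_{j-1})z\big)_{j\ge0}.
\]
We define $Y=\{z\in Z:\Gamma z\in\ell_p(Z)\}$, with $\|z\|_Y=\|\Gamma z\|_{\ell_p(Z)}$. The first assertion below is the usual description of a Besov space as a retract (compare \cite[Chapter 6]{BeL}).

\begin{proposition}\label{besov}
The space $Y$ has the following properties.
\begin{enumerate}[(i)]
\item It is isomorphic to a complemented subspace of $L_p$, the inclusion $Y\subset Z$ is continuous, and $X\oplus Y$ is isomorphic to $L_p$.
\item If $z$ is $K$-regular, then $\|z\|_Y\le\|z\|_Z+CK^{1-\alpha}\|z\|_Z^\alpha$.
\end{enumerate}
\end{proposition}

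\begin{proof}
$(i)$ Translating the interval of integration gives the telescoping estimate $\|\widetilde P_tM_j-M_j\|\le2t\varrho^j$. Hence $\|(M_i-M_{i-1})M_j\|\le8\varrho^{j-i+1}$ for $i\ge1$. Define $R:\ell_p(Z)\to Z$ by
\[
R(z_j)=\sum_j2^{-j}(M_j+M_{j-1})z_j.
\]
The matrix of $\Gamma R$ has entries $2^{i-j}(M_i-M_{i-1})(M_j+M_{j-1})$. Since $\varrho\ge4$, their norms are at most $16\varrho\,2^{-|i-j|}$, so $\Gamma R$ is bounded on $\ell_p(Z)$. For $z\in Y$ we have $R\Gamma z=\sum_j(M_j^2-M_{j-1}^2)z=z$. Thus $\Gamma R$ is a projection onto $\Gamma Y$, and $\|z\|_Z\le\|R\|\|z\|_Y$. The last assertion follows from Pe{\l}czy\'nski's decomposition method.

$(ii)$ For $j\ge1$,
\[
\|(M_j-M_{j-1})z\|_Z\le\min\{2\|z\|_Z,CK\varrho^{-j/p}\}\le C4^{-j}K^{1-\alpha}\|z\|_Z^\alpha.
\]
We multiply by $2^j$ and sum.
\end{proof}

\section{The linear obstruction}

We show here that $L_p$ does not embed into $Y$. We begin with the effect of resampling on a random measure.

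\begin{lemma}\label{coin}
Let $(\mu(A))_{A\in\D}$ be non-negative functions on $\Omega$ such that $\mu(A)=\mu(A^+)+\mu(A^-)$ and $\E\mu(A)\le C|A|$. Then, for every $t>0$,
\[
\lim_{m\to\infty}\E\Big(\sum_{A\in\D_m}\big(P_t\mu(A)\big)^{2/p}\Big)^{p/2}=0.
\]
\end{lemma}

\begin{proof}
This expression is subadditive in $\mu$ and at most $\E\mu([0,1))$. After discarding the event on which $\mu([0,1))$ is large and rescaling, we may assume that $\mu([0,1))\le1$. As $\|\cdot\|_{2/p}\le\|\cdot\|_1^{p/2}\|\cdot\|_\infty^{1-p/2}$ for sequences, it is enough to prove that $\sum_{A\in\D_m}\|P_t\mu(A)\|_2^2\to0$.

Enumerate the coordinates of $\Omega$ by $\nn$. For $R\subset\nn$, let $\E_R$ denote integration over the coordinates in $R$, and set
\[
f_m(R)=\sum_{A\in\D_m}\|\E_R\mu(A)\|_2^2.
\]
This is non-increasing in $m$. If $R=(N,\infty)$, the functions $\E_R\mu(A)$ live on a countable probability space and have integrals at most $C|A|$. So $\max_{A\in\D_m}\E_R\mu(A)\to0$ pointwise, and $f_m(R)\to0$. For fixed $m$, we also have $f_m((N,N'])\to f_m((N,\infty))$ as $N'\to\infty$. Consequently, given $d\in\nn$, there are disjoint finite sets $R_1,\dots,R_d$ such that $f_m(R_i)\le d^{-2}$ for all $i$ and all large $m$.

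Consider the orthogonal decomposition of $L_2(\Omega)$ indexed by the finite sets $F\subset\nn$, obtained by splitting each factor into constants and functions of mean zero. The operator $P_t$ multiplies the component $F$ by $e^{-t|F|}$, and $\E_R$ retains the components with $F\cap R=\varnothing$. A set with fewer than $d$ elements misses some $R_i$. So, for large $m$, we get $\sum_{A\in\D_m}\|P_t\mu(A)\|_2^2\le d^{-1}+e^{-2td}$.
\end{proof}

\begin{lemma}\label{flat}
Let $V:X\to L_p(\Omega;\ell_2)$ be a bounded operator, let $t,\ee>0$ and $N\in\nn$. There is a finitely supported $x\in X$, supported in $\bigcup_{l>N}\D_l$, such that $S(x)\equiv1$ and $\|P_tVx\|<\ee$.
\end{lemma}

\begin{proof}
Let $G_l(A)=\sum_{I\in\D_l,\,I\subset A}|Ve_I|^2$. By the Khintchine--Kahane inequality, for all finitely supported $\theta_l\ge0$,
\begin{equation}\label{KK}
\E\Big(\sum_l\theta_lG_l(A)\Big)^{p/2}\le C|A|\Big(\sum_l\theta_l\Big)^{p/2}.
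\end{equation}
Any sequence of non-negative random variables has convex combinations of its tails which converge almost surely in $[0,\infty]$ \cite[Lemma A1.1]{DS}. By a diagonal argument, we find convex combinations $\widetilde G_n=\sum_l\theta_{n,l}G_l$, over successive blocks of indices, such that $\widetilde G_n(A)$ converges almost surely to some $\nu(A)$ for every $A\in\D$. The family $\nu$ is additive, and $\E\nu(A)^{p/2}\le C|A|$.

The sequence $(\widetilde G_n(A)^{p/2})_n$ is uniformly integrable. Otherwise, along a subsequence, its integrals over suitable disjoint sets would be bounded below. For the sum $G$ of $m$ of the corresponding $\widetilde G_n(A)$, we would then have $\E G^{p/2}\ge cm$, contrary to \eqref{KK}. Hence $\widetilde G_n(A)^{1/2}\to\nu(A)^{1/2}$ in $L_p$.

Let $\mu(A)$ be the increasing limit of $\sum_{A'\in\D_m,\,A'\subset A}\nu(A')^{p/2}$. It satisfies the assumptions of Lemma \ref{coin} and dominates $\nu(A)^{p/2}$. Consider
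\[
x_n=\sum_l\theta_{n,l}^{1/2}\sum_{I\in\D_l}\pm e_I,
\]
so that $S(x_n)\equiv1$. Fix $m$. For large $n$, by Jensen's inequality, the average of $\|P_tVx_n\|^p$ over the signs is at most
\[
\E\Big(\sum_{l}\sum_{I\in\D_l}\theta_{n,l}|P_tVe_I|^2\Big)^{p/2}\le\E\Big(\sum_{A\in\D_m}\big(P_t[\widetilde G_n(A)^{1/2}]\big)^2\Big)^{p/2}.
\]
Now let $n\to\infty$ and use $(P_t[\nu(A)^{1/2}])^2\le(P_t\mu(A))^{2/p}$. By Lemma \ref{coin}, the limit is less than $\ee^p$ if $m$ is large enough.
\end{proof}

\begin{theorem}\label{small}
No subspace of $Y$ is isomorphic to $L_p$.
\end{theorem}

\begin{proof}
Assume that $W:X\to Y$ is an isomorphic embedding. The map $\Gamma$ identifies $Y$ with a subspace of an $\ell_p$-sum of copies of $L_p(\Omega;\ell_2)$, indexed by the pairs $(j,n)$. If $j,|n|\le m$, the $(j,n)$ coordinate of $\Gamma z$ has norm at most $2^{m+1}\|P_tz(n,\cdot)\|$, where $t=2^{-mp}\varrho^{-m}$.

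For each $m$, apply Lemma \ref{flat} to $Vx=((Wx)(n,\cdot))_{|n|\le m}$. We obtain disjointly supported vectors $x_m$ with $S(x_m)\equiv1$, such that each coordinate of $\Gamma Wx_m$ tends to $0$ in norm. A subsequence of $(Wx_m)$ is then equivalent to the basis of $\ell_p$. But $(x_m)$ is isometrically equivalent to the basis of $\ell_2$, a contradiction.
\end{proof}

\section{A value function on the dyadic tree}

For a real family $y$, write $\bar y_I=\frac12(y_{I^+}+y_{I^-})$ and $\Delta_Iy=\frac12(y_{I^+}-y_{I^-})$.

\begin{lemma}\label{bellman}
There is $K_p\ge1$ such that, whenever finitely supported families $x,y,\epsilon$ satisfy $y_I^2+\epsilon_I^2\le x_I^2+\bar y_I^2$ for all $I$,
\[
\big\|\sup_I|y_I|\one_I\big\|_p+\|\epsilon\|_X+\|\Delta y\|_X\le K_p\|x\|_X.
\]
\end{lemma}

\begin{proof}
Backward induction and Minkowski's inequality show that $|y_I|$ and $|\bar y_I|$ are at most $\langle(\sum_{J\subset I}x_J^2\one_J)^{1/2}\rangle_I$. They are therefore at most $\mathcal MS(x)$ on $I$, which bounds the first term. If $s$ belongs to the half $I'$ of $I$, then $y_{I'}=\bar y_I+h_I(s)\Delta_Iy$, so
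\[
\epsilon_I^2+(\Delta_Iy)^2\le x_I^2+y_{I'}^2-y_I^2-2\bar y_I(\Delta_Iy)h_I(s).
\]
The sum along the branch of $s$ telescopes, and we get
\[
S(\epsilon)^2+S(\Delta y)^2\le S(x)^2+2\Big|\sum_I\bar y_I(\Delta_Iy)h_I\Big|.
\]
By \eqref{BG} and the Cauchy--Schwarz inequality, the last sum has $L_{p/2}$ quasi-norm at most $C_p\|x\|_X\|\Delta y\|_X$. The conclusion follows.
\end{proof}

Set $\kappa=1/(2K_p)$. Let $\cP$ be the cone of non-negative, finitely supported elements of $X$. For $a\in\cP$, we define a finitely supported family $T=T(a)\ge0$ by the backward recursion
\begin{equation}\label{value}
T_I^2=|b_I|^2+\bar T_I^2,\qquad\text{where }b_I=(a_I,\kappa\Delta_IT)\in\rr^2.
\end{equation}
Thus $T_I\ge a_I$, and $T_I$ measures what remains of $a$ below $I$. We write $T^*=\sup_IT_I\one_I$.

Let $L\ge16$ be a constant, to be chosen large in terms of $p$, and let $\lambda_k=L^{-k}$. From now on, $C_p$ depends only on $p$, while $c$ and $C$ may also depend on $L$. Fix a smooth function $\psi:\rr\to[0,1]$, equal to $1$ on $[-\frac34,\frac34]$ and compactly supported in $(-1,1)$. For $T_I>0$ and $k\in\zz$, put
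\[
\psi_{k,I}=\psi(k+\log_LT_I),\qquad g_{k,I}=\psi_{k,I}\frac{b_I}{T_I},\qquad w_{k,I}=|g_{k,I}|^2.
\]
These quantities are $0$ when $T_I=0$. They depend continuously on $a$. They vanish unless $\lambda_{k+1}<T_I<\lambda_{k-1}$, which holds for at most two values of $k$. When $T_I>0$, we choose an integer $k(I)$ with $|k(I)+\log_LT_I|\le\frac12$. Finally, let
\[
W_{k,I}=\sum_{J\subset I}w_{k,J}\one_J.
\]

A dot will denote the derivative as $a$ runs through the interior of a segment of $\cP$. There, each $T_I$ is either identically zero or positive and smooth. A smooth non-negative function has zero derivative at its zeros, and we interpret $0/0$ as $0$.

\begin{proposition}\label{Tlip}
We have $\|T^*\|_p\le C_p\|a\|_X$, as well as
\[
\big\|(|b_I|\dot T_I/T_I)\big\|_X\le C_p\|\dot a\|_X,\qquad
\Big\|\Big(\sum_{k,I}\lambda_k^2|\dot g_{k,I}|^2\one_I\Big)^{1/2}\Big\|_p\le C\|\dot a\|_X.
\]
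\end{proposition}

\begin{proof}
Let $\epsilon_I$ be $T_I$ times the speed of the unit vector $(b_I,\bar T_I)/T_I\in\rr^3$. By Pythagoras' theorem,
\[
\dot T_I^2+\epsilon_I^2=|\dot b_I|^2+\big(\overline{\dot T}_I\big)^2.
\]
Apply Lemma \ref{bellman} with $y=\dot T$ and $x_I=|\dot b_I|$. Then
\[
\|x\|_X\le\|\dot a\|_X+\kappa\|\Delta\dot T\|_X\le\|\dot a\|_X+\tfrac12\|x\|_X,
\]
so that $\|x\|_X+\|\epsilon\|_X\le C_p\|\dot a\|_X$. The two displayed estimates follow, because
\[
|b_I||\dot T_I|/T_I\le x_I+\epsilon_I,\qquad T_I|\dot g_{k,I}|\le\epsilon_I+\|\psi'\|_\infty|b_I||\dot T_I|/T_I.
\]
The same argument with $y=T$, $x_I=|b_I|$ and $\epsilon=0$ gives the bound for $T^*$.
\end{proof}

\begin{lemma}\label{carleson}
Let $a\in\cP$ and $T_I>0$.
\begin{enumerate}[(i)]
\item If $\psi_{k,I}>0$, then $\sum_{j\le k}\langle W_{j,I}\rangle_I\le4L^2$.
\item $W_{k(I),I}\ge\kappa^2/128$ on at least half of $I$.
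\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_J=|b_J|^2/T_J^2$. By \eqref{value}, $\frac12\theta_JT_J\le T_J-\bar T_J\le\theta_JT_J$.

$(i)$ By telescoping, $\langle\sum_{J\subset I}(T_J-\bar T_J)\one_J\rangle_I=T_I$. So $\langle W_{j,I}\rangle_I\le2T_I/\lambda_{j+1}$. We sum over $j\le k$, using $T_I<\lambda_{k-1}$.

$(ii)$ Let $I=I_0\supset I_1\supset\cdots$ be the branch of a uniform point of $I$, and let $\theta=\kappa^2/128$. Let $n$ be the first index such that $T_{I_n}\notin(T_I/2,2T_I)$ or $\sum_{i\le n}\theta_{I_i}>\theta$. This is a bounded stopping time, and
\[
T_{I_n}-T_I=\sum_{i<n}h_{I_i}\Delta_{I_i}T-\sum_{i<n}(T_{I_i}-\bar T_{I_i}).
\]
The second sum lies in $[0,2\theta T_I]\subset[0,T_I/4]$. The first has variance at most $4\theta T_I^2/\kappa^2$, so its modulus is less than $T_I/4$ with probability at least $\frac12$. On this event, $T_{I_i}\in(T_I/2,2T_I)$ for all $i\le n$, and therefore $\sum_{i\le n}\theta_{I_i}>\theta$. Moreover, $\psi_{k(I),I_i}=1$ for $i\le n$, since $L\ge16$.
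\end{proof}

\section{Locating a random point}

For each $a\in\cP$, we now couple $\omega\in\Omega$ with a uniform point $s\in[0,1)$. The coupling will be such that $\F_{k(I)}$ often determines that $s\in I$, and it will vary with $a$ in a controlled way.

\subsection{A selection rule}

We start with an elementary fact. Let $\zeta$ be the law of a fixed function of finitely many independent Bernoulli variables, whose parameters $\varphi_J$ vary smoothly. Then
\begin{equation}\label{fisher}
\sum_\xi|\dot\zeta_\xi|\le2\sum_J|\dot\varphi_J|,\qquad
\sum_\xi\frac{\dot\zeta_\xi^2}{\zeta_\xi}\le\sum_J\frac{\dot\varphi_J^2}{\varphi_J(1-\varphi_J)}.
\end{equation}
Indeed, $\dot\zeta/\zeta$ is a conditional expectation of the logarithmic derivative of the product law, which is a sum of independent centered variables.

Choose a smooth $G:\rr\to\rr$ with $0\le G'\le2$, such that $G(u)=2u$ for $u\le\frac14$ and $G(u)=1$ for $u\ge1$. The function $\varphi(u)=(G(u)-G(u/2))/u$ is smooth and takes values in $[0,1]$. It equals $1$ for $u\le\frac14$ and $0$ for $u\ge2$. As $\varphi''$ is bounded, $|\varphi'|^2\le C\varphi(1-\varphi)$. A telescoping sum shows that $\E\varphi(U/\tau)=\tau$ for $0<\tau\le\frac12$.

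Fix an enumeration $\prec$ of $\D$ and an additional symbol $*$. Let $r$ be a finitely supported probability on $\D\cup\{*\}$ with $r(*)\ge\frac9{10}$. Given independent copies $(U_J)$ of $U$, set
\begin{gather*}
\tau_J=\frac{r(J)}{1-\sum_{J'\prec J}r(J')}\le\tfrac{10}9r(J),\qquad \varphi_J=\varphi(U_J/\tau_J),\\
\zeta_J=\varphi_J\prod_{J'\prec J}(1-\varphi_{J'}),\qquad \zeta_*=\prod_J(1-\varphi_J),
\end{gather*}
with $\varphi_J=0$ if $\tau_J=0$. Thus $\zeta$ is the law of the first success in independent trials with parameters $\varphi_J$. For fixed $(U_J)$, the ratio $\zeta_\xi/r(\xi)$ is a smooth function of $r$, and it vanishes when $r(\xi)$ is small.

Given a function $\beta$ on $\D\cup\{*\}$, let $\dot\zeta$ be the derivative of $\zeta$ in the direction $\dot r(J)=\beta(J)r(J)$, $J\in\D$. Where $\zeta_\xi>0$, define
\[
\mathcal L\beta(\xi)=\dot\zeta_\xi/\zeta_\xi-\beta(\xi).
\]
The map $\mathcal L$ is linear. When $r$ varies among probabilities with $\dot r=\beta r$, the quantity $\mathcal L\beta(\xi)$ is the logarithmic derivative of $\zeta_\xi/r(\xi)$.

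\begin{lemma}\label{select}
For every $\xi\in\D\cup\{*\}$, we have $\E\zeta_\xi=r(\xi)$ and $\PP(\zeta_\xi=1)\ge r(\xi)/8$. Moreover, there is an absolute constant $C_0$ such that, for $1\le m\le2$,
\[
\E\sum_\xi\zeta_\xi|\mathcal L\beta(\xi)|^m\le C_0\sum_\xi r(\xi)|\beta(\xi)|^m.
\]
\end{lemma}

\begin{proof}
The first identity follows from $\E\varphi_J=\tau_J$ and independence. By \eqref{geom}, we have $\PP(\varphi_J=1)\ge r(J)/4$ and $\sum_J\PP(\varphi_J\ne0)\le\frac49$. This gives the second assertion.

Let $\widetilde\beta_J=\dot\tau_J/\tau_J$. Then $|\widetilde\beta_J|\le|\beta(J)|+2\sum_{J'}r(J')|\beta(J')|$. Also, $|\dot\varphi_J|$ is at most an absolute constant times
\[
|\widetilde\beta_J|\,\big(\varphi_J(1-\varphi_J)\big)^{1/2}\,\one_{\{U_J\le2\tau_J\}}.
\]
So \eqref{fisher} and \eqref{geom} give the inequality for $m=1$ and $m=2$. We conclude by interpolation.
\end{proof}

\subsection{The coupling}

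Fix $a\in\cP$. Choose $s$ uniformly in $[0,1)$, and define \emph{signals} $\xi_k\in\D\cup\{*\}$ successively, as follows. Let $J_{k-1}$ be the last earlier signal different from $*$, or $[0,1)$ if there is none. Mark each $J$ with $s\in J\subset J_{k-1}$ independently, with probability $1-e^{-w_{k,J}}$. With probability $\frac1{10}$, let $\xi_k$ be the smallest marked interval, if there is one. In all other cases, let $\xi_k=*$. The transition probabilities are
\begin{equation}\label{kernel}
\begin{split}
Q_k(J|s,\xi_{<k})&=\tfrac1{10}(e^{w_{k,J}}-1)e^{-W_{k,J}(s)}\qquad(s\in J\subset J_{k-1}),\\
Q_k(*|s,\xi_{<k})&=\tfrac9{10}+\tfrac1{10}e^{-W_{k,J_{k-1}}(s)}.
\end{split}
\end{equation}
Only finitely many $w_{k,J}$ are non-zero, so $\xi_k=*$ for $k$ outside a fixed finite set.

Next, we generate the $\omega_k$ successively. Let $r_k$ be the conditional law of $\xi_k$ given $\omega_{<k}$. Let $\tau_{k,J}$, $\varphi_{k,J}$ and $\zeta_{k,\xi}$ be given by the selection rule, applied to $r_k$ and $\omega_k$. Given $s$, all the signals and $\omega_{<k}$, draw $\omega_k$ with density $\zeta_{k,\xi_k}/r_k(\xi_k)$ with respect to its law under $\PP$.

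Denote the resulting joint law by $\Q=\Q^a$. The density of $(s,\xi_{\le k},\omega_{\le k})$, with respect to Lebesgue measure, counting measure and $\PP$, is
\[
\Lambda_k=\prod_{j\le k}Q_j(\xi_j|s,\xi_{<j})\frac{\zeta_{j,\xi_j}}{r_j(\xi_j)}.
\]
Since $\sum_\xi\zeta_{k,\xi}=1$, \emph{the law of $\omega$ is $\PP$, whatever $a$ may be}. Furthermore, $\Q(\xi_k=\xi|\F_k)=\zeta_{k,\xi}$. Conditional expectations given $\F_k$ are obtained by integrating against $\Lambda_k$, which is in fact a finite sum. For every $\omega$, the density $\Lambda_k$ is continuous along a segment of $\cP$ and smooth in its interior.

Put
\[
m_{k,I}=m^a_{k,I}=\Q(s\in I|\F_k),\qquad \pi_{k,I}(\xi)=\Q(s\in I|\omega_{<k},\xi_k=\xi).
\]
Then $(m_{k,I})_k$ is a $\PP$-martingale with values in $[0,1]$, equal to $|I|$ for $k$ negative enough, and
\begin{equation}\label{step}
m_{k,I}=\sum_\xi\zeta_{k,\xi}\pi_{k,I}(\xi),\qquad m_{k-1,I}=\sum_\xi r_k(\xi)\pi_{k,I}(\xi).
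\end{equation}

\begin{lemma}\label{posterior}
The following hold for every $a\in\cP$.
\begin{enumerate}[(i)]
\item $\pi_{k,I}(J)\le C|I\cap J|/|J|$ for all $k\in\zz$ and $I,J\in\D$.
\item If $T_I>0$ and $k=k(I)$, then $\E_\Q\big[\one_I(s)e^{-W_{k,I}(s)}m_{k,I}\big]\ge c|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Fix a history $\xi_{\le k}$ of positive probability with $\xi_k=J$. Then $\psi_{k,J}>0$, and all the earlier intervals contain $J$. By \eqref{kernel}, for $s\in J$, the factor $Q_j(\xi_j|s,\xi_{<j})$ lies between $c_je^{-W_{j,J}(s)}$ and $c_j$, where $c_j$ does not depend on $s$. By Jensen's inequality and Lemma \ref{carleson}$(i)$, the conditional density of $s$ is at most $e^{4L^2}\one_J/|J|$. Conditioning further on $\omega_{<k}$ does not change this density. We conclude by averaging over $\xi_{<k}$.

$(ii)$ By Lemma \ref{carleson}, $\kappa^2/128\le W_{k,I}(s)\le16L^2$ on at least a quarter of $I$. Given such an $s$, some signal $\xi_j$ with $j\le k$ is an interval contained in $I$ with probability at least $\frac1{10}(1-e^{-W_{k,I}(s)})$. Consider the first such $j$. By Lemma \ref{select}, $\zeta_{j,\xi_j}=1$ with conditional probability at least $\frac18$. In that case $m_{j,I}=1$, and so $m_{k,I}=1$ almost surely.
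\end{proof}

Our main estimate concerns the logarithmic derivative $\Sigma_k=\dot\Lambda_k/\Lambda_k$. For a sequence of random variables, write
\[
\tn f=\Big\|\Big(\sum_k\lambda_k^2f_k^2\Big)^{1/2}\Big\|_{L_p(\Q)}.
\]

\begin{proposition}\label{score}
If $L$ is large enough in terms of $p$, then $\tn\Sigma\le C\|\dot a\|_X$.
\end{proposition}

\begin{proof}
Let $\sigma_k=\dot Q_k/Q_k$, evaluated at $(\xi_k,s,\xi_{<k})$, and let $\beta_k=\dot r_k/r_k$. Then
\begin{equation}\label{rec}
\Sigma_k=\Sigma_{k-1}+\sigma_k+\gamma_k,\qquad\text{where }\gamma_k=\mathcal L\beta_k(\xi_k).
\end{equation}
By \eqref{fisher},
\[
\E_\Q[\sigma_k^2|s]\le\sum_{J\ni s}\frac{\dot w_{k,J}^2}{e^{w_{k,J}}-1}\le4\sum_{J\ni s}|\dot g_{k,J}|^2.
\]
As $p<2$, Jensen's inequality and Proposition \ref{Tlip} give $\tn\sigma\le C\|\dot a\|_X$.

Differentiating $r_k(\xi)=\int\sum_{\xi_{<k}}\Lambda_{k-1}Q_k(\xi|s,\xi_{<k})\,ds$, we obtain
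\[
\beta_k(\xi_k)=\E_\Q[\Sigma_{k-1}+\sigma_k|\omega_{<k},\xi_k]=\E_\Q[\Sigma_{k-1}+\sigma_k|\omega_{\le k},\xi_k].
\]
By induction and Lemma \ref{select}, each $\Sigma_k$ is in $L_2(\Q)$. Also, $\Sigma_k$ is zero for $k$ negative enough and does not depend on $k$ for large $k$. Hence $\tn\Sigma<\infty$.

Put $\widehat\beta_k=\sum_\xi\zeta_{k,\xi}|\beta_k(\xi)|=\E_\Q\big[|\beta_k(\xi_k)|\,\big|\F_k\big]$. By \eqref{stein},
\begin{equation}\label{hat}
\tn{\widehat\beta}\le C_p\big(L^{-1}\tn\Sigma+\tn\sigma\big).
\end{equation}
We claim that $\tn\gamma\le C_p\tn{\widehat\beta}$. Together with \eqref{rec} and \eqref{hat}, this gives $\tn\Sigma\le C_p(L^{-1}\tn\Sigma+\tn\sigma)$, which proves the proposition for $L\ge2C_p$.

To prove the claim, we use a Davis decomposition. Let $A_k=\sum_{j\le k}\lambda_j^2\widehat\beta_j^2$. Write $\beta_k=\beta_k'+\beta_k''$, where $\beta_k'=\beta_k\one_{\{\lambda_k^2\beta_k^2\le A_{k-1}\}}$, and let $\gamma_k=\gamma_k'+\gamma_k''$ be the corresponding decomposition. The events $\{\zeta_{k,\xi}=1\}$ are disjoint and have conditional probability at least $r_k(\xi)/8$ given $\F_{k-1}$. On each of them, $\widehat\beta_k=|\beta_k(\xi)|$. So Lemma \ref{select} gives
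\begin{align*}
\E_\Q[|\lambda_k\gamma_k'|^2|\F_{k-1}]&\le8C_0\,\E[(A_k-A_{k-1})\one_{\{A_k\le2A_{k-1}\}}|\F_{k-1}],\\
\E_\Q[|\lambda_k\gamma_k''|^p|\F_{k-1}]&\le8C_0\,\E[(A_k-A_{k-1})^{p/2}\one_{\{A_k>2A_{k-1}\}}|\F_{k-1}].
\end{align*}
Multiply the first line by $A_{k-1}^{p/2-1}$. Both right-hand sides then have expectation at most $C_p\E(A_k^{p/2}-A_{k-1}^{p/2})$. Summing over $k$, we get
\[
\E_\Q\Big[A_\infty^{p/2-1}\sum_k|\lambda_k\gamma_k'|^2\Big]+\E_\Q\sum_k|\lambda_k\gamma_k''|^p\le C_p\E A_\infty^{p/2}=C_p\tn{\widehat\beta}^p.
\]
The claim follows, by H\"older's inequality for $\gamma'$ and by the inclusion $\ell_p\subset\ell_2$ for $\gamma''$.
\end{proof}

\subsection{The directions}

Set $f_{k,I}=\psi_{k,I}\one_Ie^{-W_{k,I}}$. Along any branch we have $\sum_{I\ni s}w_{k,I}e^{-W_{k,I}(s)}\le1$, and $a_I^2\psi_{k,I}^2\le L^2\lambda_k^2w_{k,I}$. Therefore
\begin{equation}\label{size}
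\sum_Ia_I^2f_{k,I}^2\le L^2\lambda_k^2.
\end{equation}
For $a\in\cP$ and $a_I>0$, define $u_I^a\in L_p(\Omega)$ and $v_I^a\in E$ by
\[
u_I^a=\sum_k\E_{\Q^a}[f_{k,I}(s)|\F_k],\qquad v_I^a(n,\omega)=\psi(n-\log_2\|a\|_X)\,u_I^a(\omega).
\]
They take values in $[0,2]$. In the sequel, a family is understood to vanish at the indices where it is not defined, and $a_I\wedge a_I'$ denotes $\min\{a_I,a_I'\}$.

\begin{proposition}\label{directions}
Let $a,a'\in\cP$.
\begin{enumerate}[(i)]
\item $\|(x_Iv_I^a)\|_Z\le C\|x\|_X$ for all $x\in X$.
\item $\|((a_I\wedge a_I')(v_I^a-v_I^{a'}))\|_Z\le C\|a-a'\|_X$.
\item If $\sum_it_{I,i}^2\le a_I^2$ for all $I$, then $(t_{I,i}v_I^a)_{I,i}$ is $C$-regular.
\end{enumerate}
\end{proposition}

\begin{proof}
Each $v_I^a$ involves at most two values of $n$, and each $u_I^a$ at most two values of $k$. So $(i)$ follows from \eqref{stein} and $0\le f_{k,I}\le\one_I$.

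\smallskip
$(ii)$ Along the segment from $a$ to $a'$, we have
\[
\dot u_I=\sum_k\E_\Q[\dot f_{k,I}+f_{k,I}\Sigma_k|\F_k].
\]
By \eqref{size} and Proposition \ref{score}, the family $(a_If_{k,I}\Sigma_k)_{k,I}$ has norm at most $C\|\dot a\|_X$ in $L_p(\Q;\ell_2)$. By the Cauchy--Schwarz inequality, $\dot W_{k,I}^2\le4W_{k,I}\sum_J|\dot g_{k,J}|^2\one_J$. Using $We^{-2W}\le e^{-W}$, we deduce that
\[
\sum_{k,I}a_I^2\dot f_{k,I}^2\le C\sum_I(a_I\dot T_I/T_I)^2\one_I+C\sum_{k,J}\lambda_k^2|\dot g_{k,J}|^2\one_J.
\]
Thus Proposition \ref{Tlip} and \eqref{stein} give $\|(a_I\dot u_I)\|_{L_p(\Omega;\ell_2)}\le C\|\dot a\|_X$. The $I$-th coordinate is at least $a_I\wedge a_I'$ on the whole segment, so integration yields $(ii)$ for the $u_I^a$. By the proof of $(i)$, the variation of the factor $\psi(n-\log_2\|a\|_X)$ contributes at most
\[
C\min\{\|a\|_X,\|a'\|_X\}\,\big|\log\|a\|_X-\log\|a'\|_X\big|\le C\|a-a'\|_X.
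\]

\smallskip
$(iii)$ Let $\omega'$ be the resampling of $\omega$ at time $t$. Let $B_j$ be the event that some coordinate $(j,J)$ is resampled and has its old or its new value less than $2\tau_{j,J}(\omega)$. By \eqref{geom},
\[
\PP(B_j)\le8t\,\E\sum_J\tau_{j,J}\le9t\,\Q(\xi_j\ne*)\le9t\,|\{T^*>\lambda_{j+1}\}|.
\]
If no $B_j$ with $j\le k$ occurs, then by induction $r_j$, $\zeta_j$ and $\Lambda_j$ are the same at $\omega$ and $\omega'$ for all $j\le k$. So, if $B_j$ is the first of these events to occur, \eqref{size} gives
\[
\Big(\sum_Ia_I^2\big(u_I^a(\omega)-u_I^a(\omega')\big)^2\Big)^{1/2}\le2L\sum_{k\ge j}\lambda_k\le C\lambda_j.
\]
It follows that
\[
\|(a_I(P_tu_I^a-u_I^a))\|_{L_p(\Omega;\ell_2)}^p\le Ct\sum_j\lambda_j^p|\{T^*>\lambda_{j+1}\}|\le Ct\|a\|_X^p.
\]
On the relevant copies $\{n\}\times\Omega$, the time is $2^{-np}t$ and $\|a\|_X<2^{n+1}$. This proves $(iii)$.
\end{proof}

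\section{Slowly varying norms}

We need norms which detect $v_I^a$ and depend very little on $a$. We obtain them by testing against the martingales of \emph{all} the couplings $\Q^{a'}$, with a penalty for disagreeing with $\Q^a$ at early times.

Let $\eta\in(0,\frac12]$ and $\delta\in(0,\frac14]$. For $a,a'\in\cP$ and $a_I>0$, set
\begin{align*}
\tv_{j,I}(a,a')&=|I|^{-1}\|m_{j,I}^a-m_{j,I}^{a'}\|_{L_1(\Omega)}\le2,\\
\Theta_I(a,a')&=\max\Big\{T_I(a),\ \delta\sup_j\lambda_j\tv_{j,I}(a,a')^2\Big\},\\
\chi_{k,I}(a,a')&=\min\{1,\lambda_k/\Theta_I(a,a')\}^\eta.
\end{align*}
For $z\in E$, define
\[
N_I^a(z)=\sup_{n,k\in\zz,\ a'\in\cP}\ \chi_{k,I}(a,a')\,\frac1{|I|}\,\E\big[|z(n,\cdot)|\,m_{k,I}^{a'}\big].
\]
For two equivalent norms, we write $d(N,N')=\sup_{z\ne0}|\log(N(z)/N'(z))|$.

\begin{theorem}\label{norms}
The constants $\eta$, $L$ and $\delta$ can be chosen, in this order and depending only on $p$, so that the following hold for all $a,a'\in\cP$.
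\begin{enumerate}[(i)]
\item $\sup_n\|z(n,\cdot)\|_1\le N_I^a(z)\le\|z\|_E/|I|$ for all $z\in E$, and $c\le N_I^a(v_I^a)\le2$.
\item $\|((a_I\wedge a_I')\,d(N_I^a,N_I^{a'}))\|_X\le\frac1{100}\|a-a'\|_X$.
\item $\big\|\big((\sum_iN_I^a(z_{I,i})^2)^{1/2}\big)_I\big\|_X\le C\|z\|_Z$ for all $z\in Z$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (i) and (ii)]
In $(i)$, the upper bounds are immediate. For the lower bounds, take $a'=a$. Letting $k\to-\infty$ gives the first one. Taking $k=k(I)$ and applying Lemma \ref{posterior}$(ii)$ gives the second.

We turn to $(ii)$, and work along the segment from $a$ to $a'$. Let $F_j(s)=\E_\Q[|\Sigma_j|\,|s]$, so that $\|\dot m_{j,I}\|_1\le|I|\langle F_j\rangle_I$. Fix $a''\in\cP$. On the segment, $\Theta_I(\cdot,a'')$ is the maximum of finitely many Lipschitz functions. If the term with index $j$ realizes this maximum, then $\tv_{j,I}\ge(T_I/\delta\lambda_j)^{1/2}$, and in particular $\lambda_j\ge T_I$. Hence, almost everywhere,
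\[
\frac{|\dot\Theta_I|}{\Theta_I}\le\ell_I:=\frac{|\dot T_I|}{T_I}+2\delta^{1/2}\sum_{n\ge0}L^{(n+1)/2}\langle F_{k(I)-n}\rangle_I.
\]
This bound does not depend on $a''$. So $d(N_I^a,N_I^{a'})$ is at most $\eta$ times the integral of $\ell_I$ along the segment.

By Jensen's inequality and Lemma \ref{carleson}$(i)$, we have $\langle f_{k(I),I}\rangle_I\ge c$. We now apply successively \eqref{stein} for the dyadic filtration, then \eqref{size}, then \eqref{FS} and Jensen's inequality:
\begin{align*}
\|(a_I\langle F_{k(I)-n}\rangle_I)\|_X&\le C\Big\|\Big(\sum_Ia_I^2\langle F_{k(I)-n}\rangle_I^2f_{k(I),I}^2\Big)^{1/2}\Big\|_p\\
&\le C\Big\|\Big(\sum_k\lambda_k^2(\mathcal MF_{k-n})^2\Big)^{1/2}\Big\|_p\le CL^{-n}\tn\Sigma.
\end{align*}
By Propositions \ref{Tlip} and \ref{score}, it follows that
\[
\|(a_I\ell_I)\|_X\le(C_p+C\delta^{1/2})\|\dot a\|_X,
\]
where $C_p\ge1$ depends only on $p$, and $C$ depends only on $p$ and $L$. We set $\eta=1/(200C_p)$. Once $L$ has been chosen, we shall take $\delta$ so small that $C\delta^{1/2}\le C_p$. Integration then gives $(ii)$.
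\end{proof}

For $(iii)$, we must control a different coupling in each coordinate. Fix $a\in\cP$ and a finite family of triples $(I_\iota,a^\iota,k_\iota)$, where the intervals $I_\iota$ lie in the support of $a$ and may be repeated. We abbreviate $m_j^\iota=m_{j,I_\iota}^{a^\iota}$ and $\chi_\iota=\chi_{k_\iota,I_\iota}(a,a^\iota)$, and we introduce the events
\[
G_j^\iota=\{m_j^\iota\le2m_{j,I_\iota}^a\}\in\F_j.
\]
For positive numbers $(y_\iota)$, write $\mathbf y=\sum_\iota y_\iota\one_{I_\iota}$ and $\widehat y_\iota=\sum_{\iota':\,I_{\iota'}\supset I_\iota}y_{\iota'}$. Note that $\widehat y_\iota\le\mathbf y$ on $I_\iota$.

\begin{lemma}\label{free}
There is $C_1\ge2$, depending only on $p$, such that for all $n\ge0$,
\[
\Big\|\sum_\iota y_\iota m_{k_\iota}^\iota\one_{G^\iota_{k_\iota-n}}\Big\|_q\le CC_1^n\|\mathbf y\|_q.
\]
\end{lemma}

\begin{proof}
Write $G_\iota=G^\iota_{k_\iota-n}$, and for $0\le l\le n$ let $\Phi_l=\sum_\iota y_\iota m_{k_\iota-l}^\iota\one_{G_\iota}$. By \eqref{doob} for $\Q^a$, we have $\|\Phi_n\|_q\le2q\|\mathbf y\|_q$. So it is enough to show that, for $l<n$,
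\begin{equation}\label{onestep}
\|\Phi_l\|_q\le C_1\|\Phi_{l+1}\|_q+C\|\mathbf y\|_q.
\end{equation}

Let $j_\iota=k_\iota-l$. Denote by $\varphi^\iota_J$ and $\pi^\iota_J$ the quantities $\varphi_{j_\iota,J}$ and $\pi_{j_\iota,I_\iota}(J)$ for the coupling $\Q^{a^\iota}$. By \eqref{step}, and since the signal $*$ has conditional probability at least $\frac9{10}$,
\[
m_{j_\iota}^\iota\le2m_{j_\iota-1}^\iota+\sum_J\varphi_J^\iota\pi_J^\iota,\qquad
\sum_J\E[\varphi_J^\iota\pi_J^\iota|\F_{j_\iota-1}]\le2m_{j_\iota-1}^\iota.
\]
Therefore $\Phi_l\le2\Phi_{l+1}+\sum_{j,J}V_{j,J}$, where
\[
V_{j,J}=\sum_{\iota:\,j_\iota=j}y_\iota\one_{G_\iota}\varphi_J^\iota\pi_J^\iota.
\]
The variable $V_{j,J}$ depends only on $\omega_{<j}$ and $U_{j,J}$. Reveal the coordinates in increasing order of $j$, and one at a time for each $j$. Then \eqref{BR} gives
\[
\Big\|\sum_{j,J}V_{j,J}\Big\|_q\le2C_q\|\Phi_{l+1}\|_q+C_q\Big(\sum_{j,J}\E V_{j,J}^q\Big)^{1/q}.
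\]

By Lemma \ref{posterior}$(i)$, we can write $\varphi_J^\iota\pi_J^\iota=C\theta_J^\iota\langle\one_{I_\iota}\rangle_J$ with $0\le\theta_J^\iota\le1$. Ordering the intervals which contain a given point by decreasing length, we see that
\[
\Big(\sum_{\iota:\,j_\iota=j}y_\iota\theta_J^\iota\one_{I_\iota}\Big)^q\le q\sum_{\iota:\,j_\iota=j}y_\iota\widehat y_\iota^{\,q-1}\theta_J^\iota\one_{I_\iota}.
\]
Averaging over $J$ and using Jensen's inequality, we obtain
\[
\sum_{j,J}\E V_{j,J}^q\le C\sum_\iota y_\iota\widehat y_\iota^{\,q-1}\sum_J\E[\varphi_J^\iota\pi_J^\iota]
\le C\sum_\iota y_\iota\widehat y_\iota^{\,q-1}|I_\iota|\le C\|\mathbf y\|_q^q.
\]
This proves \eqref{onestep}, with $C_1=2+2C_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norms}(iii)]
Let $r=q/2>1$ and $\vartheta=1/(q-1)$. We choose $L\ge16$ so large that Proposition \ref{score} holds and $L^{\eta\vartheta}\ge2C_1$, and we then fix $\delta$ as announced. We claim that
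\begin{equation}\label{dual}
\Big\|\sum_\iota y_\iota\chi_\iota m_{k_\iota}^\iota\Big\|_r\le C\|\mathbf y\|_r.
\end{equation}

We have $G_j^\iota=\Omega$ for $j$ negative enough. So $\chi_\iota m_{k_\iota}^\iota=\sum_{n\ge0}\phi_{\iota,n}$, where $\phi_{\iota,n}$ is the restriction of this function to the event that $n$ is the least non-negative integer for which $G^\iota_{k_\iota-n}$ occurs. The definition of $\Theta$ gives $\tv_{j,I_\iota}(a,a^\iota)\le2(\Theta_{I_\iota}(a,a^\iota)/\delta\lambda_j)^\eta$, and therefore
\[
\chi_\iota\,\tv_{j,I_\iota}(a,a^\iota)\le2\delta^{-\eta}L^{-\eta(k_\iota-j)}.
\]
Outside $G_j^\iota$, we have $m_j^\iota\le2|m_j^\iota-m_{j,I_\iota}^a|$. For $n\ge1$, we use this with $j=k_\iota-n+1$, together with the martingale property, and we obtain
\[
\E\phi_{\iota,n}\le CL^{-\eta n}|I_\iota|.
\]
This also holds trivially for $n=0$.

Put $y'_\iota=y_\iota\widehat y_\iota^{\,r-1}$ and $y''_\iota=y_\iota\widehat y_\iota^{\,-1/2}$. Then
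\[
y_\iota=(y_\iota')^\vartheta(y_\iota'')^{1-\vartheta},\qquad \mathbf y'\le\mathbf y^r,\qquad \mathbf y''\le2\mathbf y^{1/2},\qquad \frac1r=\vartheta+\frac{1-\vartheta}q.
\]
By H\"older's inequality and Lemma \ref{free},
\begin{align*}
\Big\|\sum_\iota y_\iota\phi_{\iota,n}\Big\|_r&\le\Big\|\sum_\iota y_\iota'\phi_{\iota,n}\Big\|_1^\vartheta\Big\|\sum_\iota y_\iota''\phi_{\iota,n}\Big\|_q^{1-\vartheta}\\
&\le C\big(L^{-\eta n}\|\mathbf y\|_r^r\big)^\vartheta\big(C_1^n\|\mathbf y\|_r^{1/2}\big)^{1-\vartheta}\le C2^{-n}\|\mathbf y\|_r.
\end{align*}
Summing over $n$ proves \eqref{dual}.

Now let $z_\iota\in L_p(\Omega)$ and $x_\iota=\chi_\iota\E[|z_\iota|m_{k_\iota}^\iota]/|I_\iota|$. By duality and \eqref{stein}, there are $x_\iota^*\ge0$ with $\|(\sum(x_\iota^*)^2\one_{I_\iota})^{1/2}\|_q\le C$ such that
\begin{align*}
\Big\|\Big(\sum_\iota x_\iota^2\one_{I_\iota}\Big)^{1/2}\Big\|_p&=\sum_\iota|I_\iota|x_\iota x_\iota^*=\E\sum_\iota|z_\iota|x_\iota^*\chi_\iota m_{k_\iota}^\iota\\
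&\le\|(z_\iota)\|_{L_p(\ell_2)}\Big\|\sum_\iota(x_\iota^*)^2\chi_\iota m_{k_\iota}^\iota\Big\|_r^{1/2}\le C\|(z_\iota)\|_{L_p(\ell_2)}.
\end{align*}
Here we used $\chi_\iota m_{k_\iota}^\iota\le1$ and \eqref{dual}. Taking suprema and using monotone convergence, we obtain $(iii)$ for $z$ supported on one copy $\{n\}\times\Omega$. In general, we bound the supremum over $n$ of the squares by their sum, and we use the subadditivity of $t\mapsto t^{p/2}$.
\end{proof}

\section{Non-linear absorption}

\subsection{Straightening a norm along a line}

In a Hilbert space, a shift along orthogonal directions preserves the norm. The next lemma gives a substitute for an arbitrary norm. Its main point is the small coefficient of $D$ in $(iii)$.

Given $B\ge1$, we call a \emph{frame} a pair $(N,v)$, where $N$ is a norm on $E$ and $1/B\le N(v)\le B$.

\begin{lemma}\label{frame}
Let $B\ge1$ and $\ee>0$. There exist $K\ge1$ and, for each frame, functions $\sfn,\sfc:E\to\rr$ with the following properties, where $\sfe=(\sfn^2+\sfc^2)^{1/2}$.
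\begin{enumerate}[(i)]
\item $\sfn(z+tv)=\sfn(z)$ for all $t$, and $\sfc(z+tv)\ge\sfc(z)+t/K$ for $t\ge0$.
\item $N/2\le\sfe\le2N$, and $\sfc$ and $\sfe$ are $K$-Lipschitz for $N$.
\item If $(N',v')$ is another frame, and if $d=d(N,N')$ and $D=N(v-v')$ are at most $1/K$, then
\[
|\sfc(z)-\sfc'(z)|\le K(d+D)N(z),\qquad |\sfe(z)-\sfe'(z)|\le(6d+\ee D)N(z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We define the functions whenever $1/(2B)\le N(v)\le2B$. Implicit constants depend only on $B$, and $\mu>0$ is small in terms of $B$ and $\ee$. Let
\[
\gamma(z)=\inf_t\big(t+4BN(z-tv)\big).
\]
Then $\gamma(z+tv)=\gamma(z)+t$ and $|\gamma(z)|\le4BN(z)$, and the infimum is attained with $|t|\le8BN(z)$.

Put $G(z)=N(z)^2+\mu^2\gamma(z)^2$. The strongly convex function $t\mapsto G(z-tv)$ has a unique minimizer $t_0$. We denote the minimum by $\sfn(z)^2$, with $\sfn(z)\ge0$, and we set
\[
\sigma=\operatorname{sgn}(t_0)(G-\sfn^2)^{1/2},\qquad \sfc_0=\operatorname{sgn}(\sigma)(|\sigma|-\mu^2\sfn)_+,\qquad \sfc=\sfc_0+\mu^3\gamma.
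\]
Strong convexity gives $|\sigma|\ge\mu|t_0|$. Along the line $z+tv$, the function $\sfn$ is constant and $\sigma$ is increasing. This proves $(i)$.

Let the triple $(N,v,z)$ move along a segment. All our functions are positively homogeneous in $z$, so we may assume that $N(z)=1$ at the point where we differentiate. Write
\[
\delta_1=N(\dot z)+\sup_{y\ne0}\frac{|\dot N(y)|}{N(y)},\qquad \delta_2=N(\dot v),\qquad \rho=\delta_1+\delta_2.
\]
We have $G=1+O(\mu^2)\le2$ and $t_0=O(1)$. The functions $\gamma$, $G$ and $\sfn$ are locally Lipschitz along the segment, and $t_0$ is continuous. Estimating the derivative of each minimum at a minimizer, we find that, almost everywhere, $\dot\gamma$ and $\dot\sfn$ are $O(\rho)$, and
\[
|\dot G|\le2\delta_1+O(\mu^2\rho),\qquad |(\sfn^2)^{\cdot}|\le4\delta_1+3|t_0|\delta_2+O(\mu^2\rho).
\]

Where $|\sigma|\le\mu^2\sfn$, we have $\sfc_0=0$ and $|t_0|\le2\mu$.

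Where $|\sigma|\ge\mu^2\sfn$, we have $|\sigma|\ge\mu^2/2$, so that $\dot\sfc_0=O(\mu^{-2}\rho)$. In this region,
\[
\sfn^2+\sfc_0^2=G-2\mu^2\sfn|\sigma|+\mu^4\sfn^2,
\]
and the derivative of this function has modulus at most
\[
|\dot G|+\frac{\mu^2\sfn}{|\sigma|}\big(|\dot G|+|(\sfn^2)^{\cdot}|\big)+O(\mu^2\rho).
\]
Here $\mu^2\sfn/|\sigma|\le1$ and $\mu^2\sfn|t_0|/|\sigma|\le2\mu$.

In both regions, we conclude that $\sfn^2+\sfc_0^2=1+O(\mu)$, with derivative at most $8\delta_1+O(\mu\rho)$ in modulus. Replacing $\sfc_0$ by $\sfc$ changes the value by $O(\mu^3)$ and the derivative by $O(\mu\rho)$. For $\mu$ small enough, we therefore have $\frac12\le\sfe\le2$ and
\[
|\dot\sfe|\le5\delta_1+\tfrac\ee2\delta_2,\qquad \dot\sfc=O(\mu^{-2}\rho).
\]
Integration with the frame fixed gives $(ii)$. Integration along the segment from $(N,v)$ to $(N',v')$, with $z$ fixed, gives $(iii)$ for $K$ large enough.
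\end{proof}

By Theorem \ref{norms}$(i)$, the pairs $(N_I^a,v_I^a)$ are frames for a fixed $B$. For $a,a'\in\cP$ with $a_I\wedge a_I'>0$, write
\[
d_I=d(N_I^a,N_I^{a'}),\qquad D_I=N_I^a(v_I^a-v_I^{a'}).
\]
Theorem \ref{norms} and Proposition \ref{directions}$(ii)$ give a constant $C_2$ such that
\begin{equation}\label{dD}
\begin{split}
\|((a_I\wedge a_I')d_I)\|_X&\le\tfrac1{100}\|a-a'\|_X,\\
\|((a_I\wedge a_I')D_I)\|_X&\le C_2\|a-a'\|_X.
\end{split}
\end{equation}
In particular, if $a_I>0$, then $d_I$ and $D_I$ tend to $0$ as $a'\to a$. We apply Lemma \ref{frame} with $\ee=1/(100C_2)$, and we denote the resulting functions by $\sfn_I^a$, $\sfc_I^a$ and $\sfe_I^a$.

\subsection{The profile}

The \emph{support} of $u=(x,z)\in X\oplus Z$ is the set of those $I$ for which $x_I$ or some $z_{I,i}$ is non-zero. Vectors of finite support are dense. If $u$ has finite support $F$, define
\[
\Phi_u(a)_I=\Big(x_I^2+\sum_i\sfe_I^a(z_{I,i})^2\Big)^{1/2}\qquad\big(a\in(0,\infty)^F,\ I\in F\big).
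\]
By Theorem \ref{norms}$(i)$ and the inequality $\sum_i\|z_{I,i}\|_E^2\le\|z\|_Z^2$, the map $\Phi_u$ takes its values in a compact subset of $(0,\infty)^F$.

\begin{proposition}\label{profile}
The map $\Phi_u$ has a unique fixed point $a(u)$. Along any segment of finitely supported vectors, $a(u)$ is continuous. If $u'$ has the same support as $u$ and is close enough to $u$, then
\[
\|a(u)-a(u')\|_X\le C\|u-u'\|.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{frame}, for $a,a'$ in a small neighborhood of any given point of $(0,\infty)^F$,
\[
|\Phi_u(a)_I-\Phi_u(a')_I|\le2(6d_I+\ee D_I)\Phi_u(a)_I.
\]
Let $t\in[0,1]$, and assume moreover that $t\Phi_u(a)\le2(a\wedge a')$. Then \eqref{dD} gives
\begin{equation}\label{contraction}
t\|\Phi_u(a)-\Phi_u(a')\|_X\le\tfrac{28}{100}\|a-a'\|_X\le\tfrac12\|a-a'\|_X.
\end{equation}

Consider the equation $a=t\Phi_u(a)+(1-t)\one_F$. Its solutions $(t,a)$ form a compact subset of $[0,1]\times(0,\infty)^F$. At a solution we have $t\Phi_u(a)\le a$, so \eqref{contraction} holds nearby. By the contraction principle, the solution set is locally the graph of a continuous function of $t$. The number of solutions is therefore finite and locally constant in $t$. It equals $1$ for $t=0$, hence also for $t=1$.

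Let $u'\to u$, with supports in a fixed finite set. By Theorem \ref{norms}$(i)$, the coordinates of $a(u')$ outside $F$ tend to $0$, while those in $F$ stay in a compact subset of $(0,\infty)$. By \eqref{dD} and Lemma \ref{frame}, every cluster point of $a(u')$ is a fixed point of $\Phi_u$. Hence $a(u')\to a(u)$.

Finally, let $u'$ have support $F$ and be close to $u$, and write $a=a(u)$, $a'=a(u')$. By \eqref{contraction}, Lemma \ref{frame}$(ii)$ and Theorem \ref{norms}$(iii)$,
\begin{align*}
\|a-a'\|_X&\le\|\Phi_u(a)-\Phi_u(a')\|_X+\|\Phi_u(a')-\Phi_{u'}(a')\|_X\\
&\le\tfrac12\|a-a'\|_X+C\|u-u'\|.\qedhere
\end{align*}
\end{proof}

\subsection{The shift}

\begin{proof}[Proof of Theorem \ref{B}]
Let $u=(x,z)$ have finite support $F$, and let $a=a(u)$. By Lemma \ref{frame}, the function $\sfc_I^a$ is a bijection from each line parallel to $v_I^a$ onto $\rr$. So, for $I\in F$, there are unique vectors $y_{I,i}=z_{I,i}+t_{I,i}v_I^a$ such that
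\begin{equation}\label{shift}
\sfc_I^a(y_{I,1})=x_I,\qquad \sfc_I^a(y_{I,i+1})=\sfc_I^a(z_{I,i})\quad(i\ge1).
\end{equation}
We put $y_{I,i}=0$ for $I\notin F$, and we define $H(u)=y$. Writing $t_I=(t_{I,i})_i$, we have
\begin{equation}\label{displacement}
\|t_I\|_{\ell_2}\le2Ka_I.
\end{equation}
By Proposition \ref{directions}, $y$ belongs to $Z$ and $y-z$ is $C$-regular, with $C$ independent of $u$.

Since $\sfn_I^a(y_{I,i})=\sfn_I^a(z_{I,i})$, it follows from \eqref{shift} that $\Phi_{(0,y)}(a)=\Phi_u(a)=a$. Thus $y$ has support $F$ and, by uniqueness, $a(0,y)=a(u)$. So $a$ can be recovered from $y$, and then $x$ and $z$ can be recovered from \eqref{shift}.

Conversely, let $y\in Z$ have finite support, and put $a=a(0,y)$. The equations \eqref{shift} determine $x_I$ and $z_{I,i}\in y_{I,i}+\rr v_I^a$, and \eqref{displacement} holds again. The resulting vector $u$ satisfies $\Phi_u(a)=a$, so $H(u)=y$. Hence $H$ is a bijection between the finitely supported vectors of $X\oplus Z$ and those of $Z$.

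Let $u'$ be close to $u$, with support in a fixed finite set, and use primes for the objects attached to it. For $I\in F$, write $c_{I,i}=\sfc_I^a(y_{I,i})$. Lemma \ref{frame} gives
\begin{align*}
|t_{I,i}-t_{I,i}'|&\le K\big|\sfc_I^{a'}(z_{I,i}'+t_{I,i}v_I^{a'})-c_{I,i}'\big|\\
&\le C\Big(|c_{I,i}-c_{I,i}'|+N_I^a(z_{I,i}-z_{I,i}')+|t_{I,i}|D_I+(d_I+D_I)N_I^a(y_{I,i})\Big).
\end{align*}
By \eqref{shift}, we have $|c_{I,1}-c_{I,1}'|=|x_I-x_I'|$ and
\[
|c_{I,i+1}-c_{I,i+1}'|\le C\big(N_I^a(z_{I,i}-z_{I,i}')+(d_I+D_I)N_I^a(z_{I,i})\big).
\]
Taking $\ell_2$ norms in $i$, we obtain
\begin{equation}\label{tlip}
\|t_I-t_I'\|_{\ell_2}\le C\Big(|x_I-x_I'|+\Big(\sum_iN_I^a(z_{I,i}-z_{I,i}')^2\Big)^{1/2}+a_I(d_I+D_I)\Big).
\end{equation}
For $I\notin F$, \eqref{displacement} shows that $t_I'\to0$ as $u'\to u$. So $H$ is continuous along segments.

Assume now that $u'$ also has support $F$. Then $a\le2(a\wedge a')$ for $u'$ close to $u$. By \eqref{tlip}, \eqref{dD}, Theorem \ref{norms}$(iii)$ and Proposition \ref{profile}, the family $(\|t_I-t_I'\|_{\ell_2})_I$ has norm at most $C\|u-u'\|$ in $X$. Proposition \ref{directions} then gives
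\begin{align*}
\|(y-z)-(y'-z')\|_Z&\le\big\|(\|t_I-t_I'\|_{\ell_2}v_I^{a'})\big\|_Z+2K\big\|(a_I(v_I^a-v_I^{a'}))\big\|_Z\\
&\le C\|u-u'\|.
\end{align*}
On a segment of finitely supported vectors, the support is constant except at finitely many points. This local estimate and continuity therefore show that $H$ is Lipschitz.

The same computation applies to $H^{-1}$. We use $a=a(0,y)$, and we solve $\sfc_I^a(y_{I,i}-t_{I,i}v_I^a)=\sfc_I^a(y_{I,i+1})$ for $t_{I,i}$. The additional component $x_I=\sfc_I^a(y_{I,1})$ is estimated in the same way as $c_{I,i+1}$ above. Thus $H^{-1}$ is Lipschitz as well.

By density, $H$ extends to a Lipschitz equivalence from $X\oplus Z$ onto $Z$. The set of $C$-regular vectors is closed, so $H(x,z)-z$ is $C$-regular for every $(x,z)$.
\end{proof}

\section{The uniform structure of $L_p$}

\begin{proof}[Proof of Theorem \ref{A}]
Assertion $(i)$ follows from Proposition \ref{besov} and Theorem \ref{small}.

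Let $H$ be given by Theorem \ref{B}, and put $D(x,z)=H(x,z)-z$. By Proposition \ref{besov}$(ii)$, the map $D$ takes its values in $Y$. Hence $z\in Y$ if and only if $H(x,z)\in Y$, and $H$ restricts to a bijection from $X\oplus Y$ onto $Y$.

Let $u,u'\in X\oplus Y$ and $t=\|u-u'\|_{X\oplus Z}$. The vector $D(u)-D(u')$ is $2K$-regular and has norm at most $Ct$ in $Z$. So
\[
\|D(u)-D(u')\|_Y\le C(t+t^\alpha).
\]
Since $H^{-1}$ is Lipschitz on $Z$ and the inclusion $Y\subset Z$ is continuous,
\[
t\le C\min\{\|u-u'\|_{X\oplus Y},\ \|H(u)-H(u')\|_Y\}.
\]
These two inequalities and the identity $H(x,z)=z+D(x,z)$ give the required moduli of continuity for $H$ and $H^{-1}$. Finally, $X\oplus Y$ is isomorphic to $L_p$.
\end{proof}

For Theorem \ref{C}, we recall three linear results.
\begin{enumerate}
\item There is a family $(R_\xi)_{\xi<\omega_1}$ of complemented subspaces of $L_p$, none of which contains a copy of $L_p$, such that $R_\xi$ embeds into $R_{\xi'}$ for $\xi<\xi'$, and every separable space containing copies of all of them contains a copy of $L_p$ \cite{BRS}.
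\item A subspace of $L_p$ which is isomorphic to $L_p$ contains a further copy of $L_p$ which is complemented in $L_p$ \cite[Section 9]{JMST}.
\item If a direct sum of two spaces is isomorphic to $L_p$, then one of the two spaces is isomorphic to $L_p$ (see \cite{AEO}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{C}]
Each $Y\oplus R_\xi$ is uniformly homeomorphic to $L_p\oplus R_\xi$, which is isomorphic to $L_p$. Assume that these spaces have only countably many isomorphism types. Then one type occurs for uncountably many $\xi$, and by (1) the corresponding space $Y\oplus R_\xi$ contains $L_p$. This space is isomorphic to a complemented subspace of $L_p$, so by (2) and Pe{\l}czy\'nski's decomposition method it is isomorphic to $L_p$. By (3), either $Y$ or $R_\xi$ is isomorphic to $L_p$, which is impossible.
\end{proof}

\begin{remark}
The restriction $1<p<2$ is essential to our method. The lower bound is needed for Stein's inequality and for Lemma \ref{bellman}. The upper bound is used most decisively in Proposition \ref{score}, where a conditional $L_2$ estimate for the logarithmic derivatives is turned into an $L_p$ estimate. We make no assertion here about other exponents.
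\end{remark}

\begin{problem}
Let $1<p<2$. Which complemented subspaces of $L_p$ are uniformly homeomorphic to $L_p$? In particular, is one of the spaces $R_\xi$ itself uniformly homeomorphic to $L_p$?
\end{problem}

\end{document}
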